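\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\zz}{{\bf Z}}
\newcommand{\qq}{{\bf Q}}
\newcommand{\PP}{{\bf P}}
\newcommand{\HH}{{\bf H}}
\newcommand{\oo}{\otimes}
\newcommand{\uu}{\underline}
\newcommand{\wt}{\widetilde}
\newcommand{\X}{{\cal X}}
\newcommand{\K}{\overline{K}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\Spec}{Spec}
\begin{document}

\begin{center}
{\Large\bf On motivic Hilbert 90 at the prime 2:\\[1mm]
a proof without norm quadrics}\\[4mm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\tableofcontents

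\subsection{Introduction}

Beilinson \cite{Be} and Lichtenbaum \cite{Li} predicted that Hilbert's
Theorem 90 is the weight one case of a vanishing theorem for all the
motivic complexes $\zz(n)$. At the prime $2$ this was established by
Voevodsky \cite{V,Vpub}. We give a simpler proof of his theorem.

\begin{theorem}\label{H90}
Let $k$ be an arbitrary field and $n\ge 0$. Then
$$\HH^{n+1}_{et}(\Spec k,\zz_{(2)}(n))=0.$$
\end{theorem}

For a field $F$ of characteristic $\ne2$ write $\K_n(F)=K_n^M(F)/2$ and
$H^n(F)=H^n_{et}(F,\zz/2)$. Let $(a)\in H^1(F)$ be the Kummer class of
$a\in F^*$. The norm residue map is
$$\theta_n:\K_n(F)\to H^n(F),\qquad
\{a_1,\dots,a_n\}\mapsto(a_1)\cup\dots\cup(a_n).$$
We prove the Milnor conjecture first and deduce Theorem \ref{H90} from it.

\begin{theorem}\label{MC}
The map $\theta_n$ is bijective for all $n\ge0$ and all fields of
characteristic $\ne2$.
\end{theorem}

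The question was raised in \cite{Mi}. Degree two is due to Merkurjev
\cite{Me1}, and degree three to Merkurjev and Suslin \cite{MS} and to
Rost. Voevodsky's proof for all degrees, of which \cite{Ka,Du} are
accounts, enlarges the field until every symbol of length $n$ vanishes.
A symbol is killed by the function field of its norm quadric in
$\PP^{2^{n-1}}$, and one must show that a counterexample survives this
extension. That step rests on the vanishing of motivic Margolis homology
and on two theorems of Rost: the existence of the Rost motive, and the
injectivity of the norm on zero-cycles with coefficients in $K_1$. The
proof for all primes \cite{Vl,HW} uses generalizations of all three. An
approach of another kind, through lifting of Galois representations, is
proposed in the series of preprints ending with \cite{DCF}. It plays no
role here.

\vskip 3mm\noindent
We do not try to kill symbols of length $n$. We use arbitrary smooth
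quadrics in $\PP^{2^n}$, and the induction step has two parts.

First, a counterexample in degree $n$ survives over the function field of
such a quadric. The reason is that the operation
$Sq^{2^{n+1}-1}\cdots Sq^7Sq^3Sq^1$ vanishes in bidegree $(n,n)$ by
instability, while the Cartan formula on the complement of the quadric
lets us cancel its factors one at a time. Cancelling the leftmost factor
uses the $2^n$-th power of the hyperplane class. This is why the
argument applies in $\PP^{2^n}$ and not to norm quadrics.

Second, by iterating we reach a field over which every quadratic form of
dimension $>2^n$ is isotropic. Over such a field a sum of symbols is a
single symbol, and a short calculation finishes the proof.

\vskip 3mm\noindent
The following parts of \cite{V,Vpub} are therefore neither used nor
reproved:
\begin{enumerate}
\item the Rost motive, and with it the nilpotence theorem for quadrics;
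\item Rost's injectivity theorem;
\item the description of the degree map by Thom spaces, and
characteristic numbers;
\item the Milnor operations and Margolis homology, and with them the Adem
relations and the dual Steenrod algebra;
\item Hilbert 90 for the Milnor $K$-groups of a cyclic extension.
\end{enumerate}
Besides classical facts on fields and quadratic forms and the foundations
recalled in Appendix A, we quote three things: the basic properties of the
motivic Steenrod squares, listed in Section \ref{sq}; the conditional
comparison theorem of Suslin--Voevodsky and Geisser--Levine (Theorem
\ref{SV}), applied only in the weight already settled by induction; and,
for fields of characteristic $2$ only, the computation of $\zz/2(n)$ by
Geisser and Levine. All three are external inputs to \cite{V} as well.
No result of \cite{V} is assumed.

\vskip 3mm\noindent
Several ideas are borrowed. Applying Steenrod operations to the \v Cech
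simplicial scheme of a quadric is Voevodsky's idea, and our cancellation
takes the place of his Margolis homology argument. The birational
invariance in Lemma \ref{birat} is also his \cite[\S7]{V}. The use of the
complement of a quadric as a substitute for real projective space, with
its classes $x$ and $\beta x$, is taken from Dugger and Isaksen \cite{DI}.
Working modulo the motives of anisotropic varieties is the theme of
Vishik's \cite{Vi}. Towers of function fields of quadrics, and the passage
from injectivity to surjectivity through quadratic extensions, go back to
Merkurjev \cite{Me1,Me2}. The lemmas of Section \ref{forms} and the common
slot technique of Section \ref{small} come from Bass and Tate \cite{BT}
and Elman and Lam \cite{EL1,EL2}; we include their proofs. What is new, as
far as we know, is the proof of Theorem \ref{van} by instability and the
resulting route to the theorem through fields of bounded $u$-invariant.

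\vskip 3mm\noindent
Section \ref{sq} proves the vanishing theorem for quadrics. Sections
\ref{forms} and \ref{small} do not depend on it and use no motivic
cohomology. Section \ref{comp} turns the vanishing theorem into a
statement about $\theta_n$, and Section \ref{main} carries out the
induction. Two appendices collect standard material.

\subsection{Steenrod squares and the complement of a quadric}\label{sq}

In this section $k$ is a perfect field of characteristic $\ne2$, and
motivic cohomology has coefficients $\zz/2$. Let $Q\subset\PP^d$ be a
smooth quadric hypersurface, $\X$ its \v Cech simplicial scheme, and
$\wt\X$ the cone of $\X_+\to(\Spec k)_+$ (see Appendix B). We prove the
following statement, which needs no hypothesis on the norm residue map.

\begin{theorem}\label{van}
If $n\ge0$ and $2^n\le d$, then $\wt H^{p,n}(\wt\X)=0$ for all $p\le n+1$.
\end{theorem}

The reduced motivic cohomology of pointed simplicial sheaves carries the
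Bockstein $\beta$, of bidegree $(1,0)$, and operations $P^r=Sq^{2r}$, of
bidegree $(2r,r)$. They are natural and additive, and they commute with
suspension. We use the following properties from \cite[\S\S8--9]{Red}.
Here $\tau$ is the generator of $H^{0,1}(k)$.
\begin{description}
\item[(S1)] $P^0$ is the identity, $\beta^2=0$, and $\beta$ is a derivation.
\item[(S2)] (Cartan formula)
$$P^r(uv)=\sum_{i+j=r}P^i(u)P^j(v)
+\tau\sum_{i+j=r-1}\beta P^i(u)\,\beta P^j(v).$$
\item[(S3)] (Instability) Let $u$ have bidegree $(p,q)$. If $(p,q)=(2r,r)$,
then $P^ru=u^2$. If $r>p-q$ and $r\ge q$, then $P^ru=0$.
\end{description}
Put $S_i=\beta P^{2^i-1}$ for $i\ge0$. This operation has bidegree
$(2^{i+1}-1,2^i-1)$, and $S_0=\beta$.

\begin{lemma}\label{unstable}
The operation $S_n\cdots S_1S_0$ is zero on $\wt H^{p,n}(\wt\X)$ for
$p\le n+1$.
\end{lemma}
\begin{proof}
First let $u$ be a class of bidegree $(p,n)$ with $p\le n$, on any pointed
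simplicial sheaf. Put $m=2^n-1$. The class $w=S_{n-1}\cdots S_0u$ has
bidegree $(2m+p-n,m)$. By (S3), $P^mw$ is $w^2$ if $p=n$ and is zero if
$p<n$. In both cases $S_nw=\beta P^mw=0$.

This leaves the case $p=n+1$. Since $H^{n+1,n}(k)=0$, the boundary map
$H^{n,n}(\X)\to\wt H^{n+1,n}(\wt\X)$ is surjective. It commutes with the
operations, so we can apply the first case to $\X_+$.
\end{proof}

Write $A=\wt H^{*,*}(\wt\X)$. Let $U=\PP^d-Q$, and let $h\in H^{2,1}(U)$
be the hyperplane class.

\begin{lemma}\label{free}
Every element of $\wt H^{*,*}(\wt\X\wedge U_+)$ has a unique expression
$\sum_{j=0}^dc_jh^j$ with $c_j\in A$.
\end{lemma}
\begin{proof}
Tensor the Gysin triangle $M(U)\to M(\PP^d)\to M(Q)(1)[2]$ with the
reduced motive of $\wt\X$. The third term becomes zero, because
$\wt\X\wedge Q_+$ is contractible (Lemma \ref{cech}). So we may replace
$U$ by $\PP^d$, and then the statement is the projective bundle theorem
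(A2).
\end{proof}

As $Q$ has degree two, the class of ${\cal O}(1)$ in
${\rm Pic}(U)=H^{2,1}(U,\zz)$ is killed by $2$. It is therefore the
integral Bockstein of a class $x\in H^{1,1}(U)$, which we fix. From
(S1)--(S3) we get
\begin{equation}\label{xh}
\beta x=h,\quad \beta h=0,\quad P^ix=0\ \ (i>0),\quad
P^i(h^j)=\binom ji h^{i+j}.
\end{equation}
For $m\ge1$ let $A_{<m}$ be the subgroup $A+Ah+\dots+Ah^{m-1}$ of
$\wt H^{*,*}(\wt\X\wedge U_+)$.

\begin{lemma}\label{double}
Let $u,c\in A$ and $m\ge1$. If $ux+ch^m\in A_{<m}$, then
$$\beta P^{2m-1}(u)\,x+\beta P^{m-1}(c)\,h^{2m}\in A_{<2m}.$$
\end{lemma}
\begin{proof}
Apply $\beta P^r$ with $r=2m-1$. By (S2) and (\ref{xh}),
$$P^r(ux)=P^r(u)\,x+\tau\,\beta P^{r-1}(u)\,h.$$
Hence $\beta P^r(ux)$ differs from $\beta P^r(u)\,x$ by an element of
$Ah\subset A_{<2m}$. For $a\in A$ the same formulas give
$$\beta P^r(ah^j)=\sum_{i=0}^j\binom ji\,\beta P^{r-i}(a)\,h^{i+j}
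\qquad(0\le j\le m).$$
The exponent $i+j$ is less than $2m$ unless $i=j=m$, and that term is
$\beta P^{m-1}(a)\,h^{2m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{van}]
Keep $Q$ fixed and use induction on $n$. The groups of negative weight are
zero. Let $y\in A^{p,n}$ with $p\le n+1$. By Lemma \ref{free},
$$yx=\sum_{j=0}^d c_jh^j,\qquad c_j\in A^{p+1-2j,\;n+1-j}.$$
For $j\ge2$ the weight $n+1-j$ is less than $n$, and
$p+1-2j\le(n+1-j)+1$. So $c_j=0$ by induction, and $yx=c_0+c_1h$.
Applying $\beta$ gives
\begin{equation}\label{first}
\beta(y)\,x+(y+\beta c_1)\,h=\beta c_0 .
\end{equation}
Define $y_0=y$ and $y_{i+1}=S_iy_i$. We claim that
\begin{equation}\label{chain}
y_{i+1}\,x+y_i\,h^{2^i}\in A_{<2^i}\qquad\mbox{for all }i\ge1.
\end{equation}
For $i=1$, apply Lemma \ref{double} with $m=1$ to (\ref{first}), and note
that $\beta(y+\beta c_1)=y_1$. The step from $i$ to $i+1$ is Lemma
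\ref{double} with $m=2^i$.

By Lemma \ref{unstable}, $y_{n+1}=0$. Suppose that $y_{i+1}=0$ with
$1\le i\le n$. Since $2^i\le d$, relation (\ref{chain}) and the uniqueness
in Lemma \ref{free} give $y_i=0$. Descending in this way we find
$\beta y=y_1=0$.

We have shown that $\beta$ vanishes on $A^{p,n}$ for every $p\le n+1$. In
particular it kills $c_1\in A^{p-1,n}$. Now (\ref{first}) reads
$yh=\beta c_0$, and Lemma \ref{free} gives $y=0$.
\end{proof}

\subsection{Pfister forms and symbols}\label{forms}

The four statements of this section are classical. Here and in the next
section, fields have characteristic $\ne2$ and quadratic forms are
nondegenerate. We write $D(\varphi)$ for the set of nonzero values of a
form $\varphi$. An isotropic form represents every element. Consequently,
if $\varphi,\psi$ are nonzero forms and $\varphi\perp-\psi$ is isotropic,
then $D(\varphi)\cap D(\psi)\ne\emptyset$.

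For a sequence $\uu b=(b_1,\dots,b_m)$ in $F^*$, let $\{\uu b\}\in\K_m(F)$
be its symbol, and put
$$\pf{\uu b}=\langle1,-b_1\rangle\oo\dots\oo\langle1,-b_m\rangle
=\langle1\rangle\perp\pf{\uu b}'.$$
The empty sequence has symbol $1$ and form $\langle1\rangle$. The ring
$\K_*(F)$ is commutative, and for $s,t\in F^*$ it satisfies
\begin{equation}\label{st}
\{s,-s\}=0,\qquad \{s,t\}=\{s+t,-st\}\quad\mbox{if }s+t\ne0.
\end{equation}
The second relation is the expansion of $\{s/(s+t),t/(s+t)\}=0$.

\begin{lemma}\label{slot}
Let $\varphi$ be a form over $F$, and let $J\subset\K_*(F)$ be the ideal
generated by the $\{z\}$ with $z\in D(\varphi)$. Let $\uu b$ have length $m$.
\begin{enumerate}
\item If $-e\in D(\varphi\oo\pf{\uu b}')$, then
$\{\uu b\}\equiv\{e,e_2,\dots,e_m\}$ modulo $J$ for some $e_i\in F^*$.
\item If $z\in D(\varphi\oo\pf{\uu b})$, then $\{z,\uu b\}\in J$.
\end{enumerate}
\end{lemma}
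\begin{proof}
We compute modulo $J$ and use induction on $m$. For $m=0$, (1) is vacuous
and (2) is the definition of $J$. Let $\uu b=(\uu c,b)$.

(1) We have $\pf{\uu b}'=\pf{\uu c}'\perp-b\pf{\uu c}$. So $e=f+bz$, where
$-f$ is a value of $\varphi\oo\pf{\uu c}'$ and $z$ is a value of
$\varphi\oo\pf{\uu c}$, either of which may be zero. If $z=0$, apply (1)
to $\uu c$. Otherwise (2) for $\uu c$ gives $\{\uu b\}\equiv\{\uu c,bz\}$,
which settles the case $f=0$. If also $f\ne0$, then
$\{\uu c\}\equiv\{f,\dots\}$ by (1) for $\uu c$, and
$\{f,bz\}=\{e,-fbz\}$ by (\ref{st}).

(2) Write $z=s-e$, with $s$ a value of $\varphi$ and $-e$ a value of
$\varphi\oo\pf{\uu b}'$. If $e=0$, then $\{z\}\in J$. Otherwise (1) shows
that $\{z,\uu b\}$ is congruent to a multiple of $\{z,e\}$. By (\ref{st}),
$\{z,e\}$ is zero if $s=0$ and equals $\{s,-ze\}\in J$ if $s\ne0$.
\end{proof}

\begin{cor}\label{values}
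If $z\in D(\pf{\uu b})$, then $\{z,\uu b\}=0$. If $\pf{\uu b}$ is
isotropic, then $\{\uu b\}=0$.
\end{cor}
\begin{proof}
Take $\varphi=\langle1\rangle$ in Lemma \ref{slot}, so that $J=0$. The
first claim is (2). If $\pf{\uu b}$ is isotropic, then
$-1\in D(\pf{\uu b}')$, and (1) applies with $e=1$.
\end{proof}

Now let $L=F(\sqrt a)$ be a quadratic field extension, with norm $N$.
Define the $F$-linear map $\ell:L\to F$ by $\ell(s+t\sqrt a)=t$. Its
kernel is $F$.

\begin{lemma}\label{BT}
For $\lambda,\mu\in L^*$ there are $f,g\in F^*$ with
$\{f\lambda,g\mu\}=0$. For $n\ge1$ the group $\K_n(L)$ is generated by the
symbols $\{\lambda,\uu b\}$, where $\lambda\in L^*$ and $\uu b$ is a
sequence in $F^*$.
\end{lemma}
\begin{proof}
If $\lambda$ or $\mu$ lies in $F$, scale it to $1$. Otherwise scale so that
$\ell(\lambda)=-\ell(\mu)$. Then $\lambda+\mu\in F$, and a common scaling
makes this sum $0$ or $1$. This proves the first claim. The resulting
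identity $\{\lambda,\mu\}=\{f,g\}+\{f,\mu\}+\{\lambda,g\}$ lowers the
number of entries outside $F$ in any symbol which has at least two.
\end{proof}

\begin{lemma}\label{descent}
Let $\lambda\in L^*$, and let $\uu b$ be a sequence of length $n-1$ in
$F^*$. If $\pf{N\lambda,\uu b}$ is isotropic over $F$, then
$\{\lambda,\uu b\}$ lies in the image of $\K_n(F)\to\K_n(L)$.
\end{lemma}
\begin{proof}
Write $\lambda=s+t\sqrt a$. In the basis $1,\sqrt a$, the $F$-form
$v\mapsto\ell(\lambda v^2)$ on $L$ is $tX^2+2sXY+atY^2$. Its determinant
is $-N\lambda$, so it is similar to $\pf{N\lambda}$. Hence the $F$-form
$v\mapsto\ell(\lambda\cdot\pf{\uu b}(v))$ on $L^{2^{n-1}}$ is similar to
$\pf{N\lambda,\uu b}$. Choose an isotropic vector $v\ne0$ for it, and put
$z=\pf{\uu b}(v)$. Then $\lambda z\in F$. Now apply Corollary \ref{values}
over $L$. If $z=0$, then $\{\uu b\}_L=0$. If $z\ne0$, then
$\{\lambda,\uu b\}=\{\lambda z,\uu b\}$.
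\end{proof}

\subsection{Computations over fields of bounded $u$-invariant}\label{small}

Let $\Ker_n(F)$ and $\Cok_n(F)$ be the kernel and cokernel of $\theta_n$
over $F$. We write $u(F)\le2^n$ if every form over $F$ of dimension greater
than $2^n$ is isotropic. The later sections need only Theorem \ref{base}.

\begin{definition}
$MC(m)$ is the statement that $\theta_j$ is bijective for all $j\le m$ and
all fields of characteristic $\ne2$.
\end{definition}

\begin{theorem}\label{base}
Let $n\ge2$, assume $MC(n-1)$, and suppose that $u(F)\le2^n$. Then
$\Ker_n(F)=0$, and $\Cok_n(F)\to\Cok_n(L)$ is injective for every
quadratic extension $L/F$.
\end{theorem}

For the rest of the section, $n\ge2$ and $u(F)\le2^n$. For a Pfister form
$\varphi$, let $Z(\varphi)\subset\K_*(F)$ be the subgroup generated by the
symbols $\{\uu d\}$ such that $\varphi\oo\pf{\uu d}$ is isotropic.

\begin{lemma}\label{link}
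Let $r\in\{0,1\}$ and $m=n-r$. Let $\varphi,\psi$ be $r$-fold Pfister
forms, and let $\uu b,\uu c$ be sequences of length $m$ in $F^*$. Then
there are a sequence $\uu e$ of length $m-1$ in $F^*$ and elements
$b,c\in F^*$ such that
$$\{\uu b\}\equiv\{\uu e,b\}\bmod Z(\varphi),\qquad
\{\uu c\}\equiv\{\uu e,c\}\bmod Z(\psi).$$
\end{lemma}
\begin{proof}
Suppose that $\uu b=(\uu e,\uu b_1)$ and $\uu c=(\uu e,\uu c_1)$, with
$\uu e$ of length $j$ and $0\le j\le m-2$. It suffices to show that $j$ can
be increased without changing the two congruence classes. The forms
$$\varphi\oo\pf{\uu e}\oo\pf{\uu b_1}'\qquad\mbox{and}\qquad
\psi\oo\pf{\uu e}\oo\pf{\uu c_1}'$$
both have dimension $2^n-2^{r+j}>2^{n-1}$. Since $u(F)\le2^n$, they have a
common nonzero value $-f$. By Lemma \ref{slot}(1), $\{\uu b_1\}$ is a
symbol $\{f,\dots\}$ plus a sum of symbols $\{z,\dots\}$ with
$z\in D(\varphi\oo\pf{\uu e})$. For such $z$ the form
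$\varphi\oo\pf{\uu e,z}$ is isotropic, because $\varphi\oo\pf{\uu e}$
represents both $1$ and $z$. Multiplying by $\{\uu e\}$ we obtain
$\{\uu b\}\equiv\{\uu e,f,\dots\}$ modulo $Z(\varphi)$. In the same way
$\{\uu c\}\equiv\{\uu e,f,\dots\}$ modulo $Z(\psi)$.
\end{proof}

\begin{lemma}\label{single}
\begin{enumerate}
\item Every element of $\K_n(F)$ is a symbol.
\item Let $L/F$ be quadratic, and let $G$ be the cokernel of
$\K_n(F)\to\K_n(L)$. Every element of $G$ is the class of a symbol
$\{\lambda,\uu b\}$, where $\lambda\in L^*$ and $\uu b$ is a sequence in
$F^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Corollary \ref{values}, $Z(\langle1\rangle)=0$. So Lemma \ref{link}
with $r=0$ writes a sum of two symbols as
$\{\uu e,b\}+\{\uu e,c\}=\{\uu e,bc\}$.

(2) By Lemma \ref{BT} it is enough to treat the class $\xi\in G$ of a sum
$\{\lambda,\uu b\}+\{\mu,\uu c\}$. Scaling $\lambda$ and $\mu$ by elements
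of $F^*$ does not change $\xi$, so by the same lemma we may assume that
$\{\lambda,\mu\}=0$. Apply Lemma \ref{link} with $\varphi=\pf{N\lambda}$
and $\psi=\pf{N\mu}$. By Lemma \ref{descent}, the elements of degree $n$
in $\{\lambda\}Z(\varphi)$ and $\{\mu\}Z(\psi)$ vanish in $G$. Therefore,
in $G$,
$$\xi=\{\uu e\}\bigl(\{\lambda,b\}+\{\mu,c\}\bigr)
=\{\uu e\}\{c\lambda,b\mu\}.$$
The second equality holds because $\{\lambda,\mu\}=0$ and $\{\uu e,c,b\}$
comes from $F$.

The $L$-form $\chi=\pf{\uu e}\oo\pf{c\lambda,b\mu}'$ has dimension
$3\cdot2^{n-2}$. The $F$-form $\ell\circ\chi$ has dimension
$3\cdot2^{n-1}>2^n$, so it is isotropic. Thus $\chi$ has a value in $F^*$
or is itself isotropic. In either case $-f\in D(\chi)$ for some
$f\in F^*$. By Lemma \ref{slot}(1) over $L$, there is $\nu\in L^*$ with
$\{c\lambda,b\mu\}\equiv\{f,\nu\}$ modulo the ideal generated by the
values of $\pf{\uu e}_L$. That ideal is annihilated by $\{\uu e\}$
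(Corollary \ref{values}). Hence $\xi$ is the class of $\{\nu,\uu e,f\}$.
\end{proof}

\begin{lemma}\label{hyp}
If $\uu b$ has length $n$ and $\{\uu b\}=0$ in $\K_n(F)$, then
$\pf{\uu b}$ is isotropic.
\end{lemma}
\begin{proof}
Let $I$ be the fundamental ideal of the Witt ring of $F$. The ideal
$I^{n+1}$ is generated by the $(n+1)$-fold Pfister forms. These are
isotropic, hence hyperbolic \cite[Ch.~X, \S1]{Lam}, so $I^{n+1}=0$.
Milnor's homomorphism $\K_n(F)\to I^n/I^{n+1}$ \cite[Theorem 4.1]{Mi}
sends $\{\uu b\}$ to the class of $\pf{\uu b}$. This form is therefore
hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{base}]
For a quadratic extension $L=F(\sqrt a)$, the sequence of Galois modules
$0\to\zz/2\to\zz/2[{\rm Gal}(L/F)]\to\zz/2\to0$ gives the exact sequence
\begin{equation}\label{quad}
H^{n-1}(L)\xrightarrow{\rm cor}H^{n-1}(F)\xrightarrow{(a)\cup}
H^n(F)\to H^n(L)\xrightarrow{\rm cor}H^n(F).
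\end{equation}
The norm maps of Milnor $K$-theory satisfy the projection formula and
correspond under $\theta$ to corestriction \cite[Ch.~7]{GS}.

By Lemma \ref{single}(1), an element of $\Ker_n(F)$ is a symbol
$\{a,\uu b\}$. If $a$ is a square, it is zero. Otherwise put
$L=F(\sqrt a)$. By (\ref{quad}) and $MC(n-1)$ we have $\{\uu b\}=N\eta$
for some $\eta\in\K_{n-1}(L)$. Then $\{a,\uu b\}=N(\{a\}_L\,\eta)=0$.
Thus $\Ker_n(F)=0$.

Now let $L=F(\sqrt a)$ be any quadratic extension, and let
$\alpha\in H^n(F)$ be such that $\alpha_L$ is in the image of $\theta_n$.
We must show that $\alpha$ is in the image of $\theta_n$, and we are free
to change $\alpha$ by elements of that image. By Lemma \ref{single}(2) we
may assume that $\alpha_L=\theta_n\{\lambda,\uu b\}$ with $\uu b$ in
$F^*$. Then
$$\theta_n\{N\lambda,\uu b\}={\rm cor}(\alpha_L)=0,$$
so $\{N\lambda,\uu b\}=0$ by the first part. By Lemmas \ref{hyp} and
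\ref{descent}, $\{\lambda,\uu b\}$ comes from $\K_n(F)$. Changing $\alpha$
again, we may assume that $\alpha_L=0$. By (\ref{quad}), $\alpha$ lies in
$(a)\cup H^{n-1}(F)$, which is in the image of $\theta_n$ by $MC(n-1)$.
\end{proof}

\subsection{Comparison with \'etale cohomology}\label{comp}

We now show that a failure of Theorem \ref{MC} in degree $n$ persists over
the function field of a large quadric.

\begin{theorem}\label{inj}
Let $n\ge2$ and assume $MC(n-1)$. Let $k$ be a field of characteristic
$\ne2$, and let $Q$ be a smooth quadric hypersurface in $\PP^{2^n}_k$.
Then the maps
$$\Ker_n(k)\to\Ker_n(k(Q)),\qquad\Cok_n(k)\to\Cok_n(k(Q))$$
are injective.
\end{theorem}

Passing to the perfect closure changes neither $H^n$ nor $\K_n$. For
$\K_n$, note that in characteristic $p>2$ the perfect closure is the direct
limit along the Frobenius map, which acts on $\K_n$ as $p^n=1$. So we may
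assume that $k$ is perfect, and we do so for the rest of the section.

Let $\pi:(Sm/k)_{et}\to(Sm/k)_{Nis}$ be the change of topology, and let
$B(m)$ be the canonical truncation of ${\bf R}\pi_*\mu_2^{\oo m}$ in
degrees $\le m$. By (A1) there is a natural map $\zz/2(m)\to B(m)$. It is
a morphism of $DM^{eff}_-(k)$ \cite[\S6]{SV}, and we complete it to a
triangle
\begin{equation}\label{tri}
\zz/2(m)\to B(m)\to C(m)\to\zz/2(m)[1].
\end{equation}

\begin{theorem}[Suslin--Voevodsky, Geisser--Levine]\label{SV}
If $MC(m)$ holds, then $C(m)=0$.
\end{theorem}

This is proved in \cite{SV} under resolution of singularities, and in
\cite[Theorem 1.1]{GL} in general. The higher Chow groups used in
\cite{GL} agree with motivic cohomology by \cite{Vcomp}. We use the theorem
for $m=n-1$ only. Put $C=C(n)$.

\begin{lemma}\label{birat}
Assume $MC(n-1)$. For a smooth connected $X$ over $k$ one has
$\HH^*(X,C)=\HH^*(k(X),C)$. A dominant morphism $Y\to X$ of smooth connected
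schemes, with $k(Y)/k(X)$ purely transcendental, induces an isomorphism on
$\HH^*(-,C)$.
\end{lemma}
\begin{proof}
We use the contraction $(-)_{-1}$ of (A3). By (A4), multiplication by the
class of the coordinate of ${\bf G}_m$ gives compatible isomorphisms
$$\zz/2(n-1)[-1]\cong\zz/2(n)_{-1},\qquad
{\bf R}\pi_*\mu_2^{\oo(n-1)}[-1]\cong({\bf R}\pi_*\mu_2^{\oo n})_{-1}.$$
Contraction commutes with cohomology sheaves, so the second one truncates
to $B(n-1)[-1]\cong B(n)_{-1}$. Hence $C_{-1}\cong C(n-1)[-1]$, which is
zero by Theorem \ref{SV}.

Each cohomology sheaf ${\cal F}$ of $C$ thus has ${\cal F}_{-1}=0$, and its
Gersten resolution (A3) has only the generic term. So
${\cal F}(X)={\cal F}(k(X))$ and $H^i_{Nis}(X,{\cal F})=0$ for $i>0$. The
hypercohomology spectral sequence, which converges because $X$ has finite
cohomological dimension, gives the first claim. By the first claim we may
replace $Y$ by $X\times{\bf A}^r$ in the second, and homotopy invariance
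applies.
\end{proof}

\begin{lemma}\label{kercok}
Assume $MC(n-1)$. For finitely generated extensions $F/k$ there are natural
isomorphisms $\HH^{n-1}(F,C)=\Ker_n(F)$ and $\HH^n(F,C)=\Cok_n(F)$.
\end{lemma}
\begin{proof}
The triangle (\ref{tri}) and (A1) give an exact sequence
\begin{multline*}
H^{n-1,n}(F,\zz/2)\to H^{n-1}(F)\to\HH^{n-1}(F,C)\\
\to\K_n(F)\xrightarrow{\theta_n}H^n(F)\to\HH^n(F,C)\to0.
\end{multline*}
For $\eta\in\K_{n-1}(F)$ the first arrow sends $\tau\eta$ to
$\theta_{n-1}(\eta)$. So it is surjective by $MC(n-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inj}]
Let $\X$ and $\wt\X$ be as in Section \ref{sq}, and let $p\le n$. In these
degrees truncation does not affect hypercohomology, so Lemma \ref{cech}
gives
$$\wt\HH^p(\wt\X,B(n))=\wt H^p_{et}(\wt\X,\mu_2^{\oo n})=0.$$
By Theorem \ref{van}, $\wt H^{p+1,n}(\wt\X,\zz/2)=0$. The triangle
(\ref{tri}) now gives $\wt\HH^p(\wt\X,C)=0$. Hence
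$\HH^p(k,C)\to\HH^p(\X,C)$ is injective.

The projection $\X\times Q\to\X$ is given in degree $j$ by
$Q^{j+1}\times Q\to Q^{j+1}$. These schemes are connected, since
$\dim Q>0$. The generic fibre is a smooth quadric with a rational point, so
it is a rational variety. By Lemma \ref{birat}, the projection induces an
isomorphism on $\HH^*(-,C)$ in each simplicial degree, and therefore on
the simplicial schemes (Appendix B).

Thus $\HH^p(k,C)\to\HH^p(\X\times Q,C)$ is injective. This map factors
through $\HH^p(Q,C)$, which equals $\HH^p(k(Q),C)$ by Lemma \ref{birat}.
Take $p=n-1$ and $p=n$, and apply Lemma \ref{kercok}.
\end{proof}

\subsection{Main theorem}\label{main}

We combine Theorems \ref{base} and \ref{inj} by means of a tower of
function fields.

\begin{lemma}\label{tower}
Let $n\ge2$ and assume $MC(n-1)$. Every field $F$ of characteristic $\ne2$
has an extension $F'$ with $u(F')\le2^n$ such that
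$\Ker_n(F)\to\Ker_n(F')$ and $\Cok_n(F)\to\Cok_n(F')$ are injective.
\end{lemma}
\begin{proof}
Well-order the forms of dimension $2^n+1$ over $F_0=F$. Pass successively
to the function fields of their quadrics, each taken over the field
already constructed, and take unions at limit ordinals. This gives a field
$F_1$ over which all these forms are isotropic. Construct $F_{i+1}$ from
$F_i$ in the same way, and put $F'=\bigcup_iF_i$. Every form over $F'$ is
defined over some $F_i$, so $u(F')\le2^n$. The functors $\Ker_n$ and
$\Cok_n$ commute with directed unions, so the injectivity follows from
Theorem \ref{inj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MC}]
The statement $MC(1)$ is Kummer theory. Let $n\ge2$ and assume $MC(n-1)$.
Let $F$ be any field of characteristic $\ne2$, and choose $F'$ as in Lemma
\ref{tower}. By Theorem \ref{base}, $\Ker_n(F')=0$, so $\Ker_n(F)=0$. By
the same theorem, for $a\in F^*$ the composite
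$$\Cok_n(F)\to\Cok_n(F')\to\Cok_n(F'(\sqrt a))$$
is injective. It factors through $\Cok_n(F(\sqrt a))$. So every quadratic
extension of every field of characteristic $\ne2$ induces an injection on
$\Cok_n$. The same holds for finite extensions of odd degree, since
restriction followed by the norm is multiplication by the degree.

A class $\alpha\in H^n(F)$ vanishes over some finite Galois extension
$E/F$. The fixed field of a Sylow $2$-subgroup of ${\rm Gal}(E/F)$ has odd
degree over $F$, and $E$ is a tower of quadratic extensions over it. Hence
$\Cok_n(F)\to\Cok_n(E)$ is injective, and $\alpha$ is zero in $\Cok_n(F)$.
This proves $MC(n)$.
\end{proof}

For fields of characteristic $2$ we quote \cite[\S8]{GLp}.

\begin{theorem}[Geisser--Levine]\label{char2}
On smooth schemes over a perfect field of characteristic $p>0$, the complex
of Zariski sheaves $\zz/p(n)$ is naturally quasi-isomorphic to
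$\Omega^n_{\log}[-n]$. Here $\Omega^n_{\log}$ is the \'etale sheaf of
logarithmic $n$-forms, restricted to the Zariski site.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{H90}]
We first check two facts, for any field $k$.
\begin{itemize}
\item[(a)] The map $H^{n,n}(k,\zz/2)\to\HH^n_{et}(k,\zz/2(n))$ is
surjective.
\item[(b)] On the small \'etale site of $k$, the complex $\zz/2(n)$ has
cohomology in at most one degree.
\end{itemize}
In characteristic $\ne2$ they follow from Theorem \ref{MC} and (A1). In
characteristic $2$, the field $k$ is a filtered union of smooth
${\bf F}_2$-algebras. Theorem \ref{char2} then gives (b), and it identifies
the map in (a) with the identity of $\Omega^n_{\log}(k)$.

Put $T=\HH^{n+1}_{et}(k,\zz_{(2)}(n))$, and consider the exact sequence
$$\HH^n_{et}(k,\zz_{(2)}(n))\to\HH^n_{et}(k,\zz/2(n))\to
T\xrightarrow{\;2\;}T.$$
Every class in $H^{n,n}(k,\zz/2)=K^M_n(k)/2$ has an integral lift. By (a)
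the first arrow is surjective, so $T$ has no element of order $2$.

On the other hand, $\HH^{n+1}_{et}(k,\qq(n))=0$, because $\qq(n)$ vanishes
in degrees $>n$ and Galois invariants are exact on discrete modules over
$\qq$. So $T$ is a quotient of $\HH^n_{et}(k,\qq/\zz_{(2)}(n))$. By (b),
the complexes $\zz/2^r(n)$ and their direct limit $\qq/\zz_{(2)}(n)$ have
\'etale cohomology sheaves in at most one degree. The last group is
therefore a Galois cohomology group of a $2$-primary torsion module, and
so it is $2$-primary torsion. Hence $T=0$.
\end{proof}

\subsection{Appendix A. Standard facts on motivic cohomology}

These are the foundational results used above. None of them depends on the
Milnor conjecture. In (A2)--(A4) the base field $k$ is perfect.

\begin{description}
\item[(A1)] The complex $\zz(n)$ is zero in degrees $>n$, and it is zero
for $n<0$. For a field $F$, the groups $H^{p,n}(F,-)$ vanish for $p>n$, and
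$H^{n,n}(F,\zz)=K_n^M(F)$. For smooth $X$ one has
$H^{2,1}(X,\zz)={\rm Pic}(X)$. In characteristic $\ne2$, the \'etale
sheafification of $\zz/2(n)$ is $\mu_2^{\oo n}=\zz/2$, compatibly with
products. The resulting map to \'etale cohomology is $\theta_n$ on
$H^{n,n}(F,\zz/2)$ and sends $\tau$ to $1$. See
\cite[Lectures 3--5 and 10]{MVW}.

\item[(A2)] For a smooth divisor $Z$ in a smooth scheme $X$ there is a
distinguished triangle $M(X-Z)\to M(X)\to M(Z)(1)[2]$ in $DM^{eff}_-(k)$
\cite[Lecture 15]{MVW}. For a pointed simplicial sheaf $Y$, the map
$(c_j)\mapsto\sum c_jh^j$ is an isomorphism
$$\bigoplus_{j=0}^d\wt H^{p-2j,q-j}(Y)\to\wt H^{p,q}(Y\wedge\PP^d_+),$$
where $h$ is the hyperplane class \cite[\S4]{Red}.

\item[(A3)] An object $K$ of $DM^{eff}_-(k)$ has a contraction $K_{-1}$,
with
$$\HH^*(X\times{\bf G}_m,K)=\HH^*(X,K)\oplus\HH^*(X,K_{-1}).$$
Contraction is a triangulated functor and commutes with cohomology sheaves.
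Let ${\cal F}$ be a homotopy invariant Nisnevich sheaf with transfers. On a
smooth scheme its Zariski and Nisnevich cohomology agree, and it has a
flasque Zariski resolution whose $i$-th term is the sum, over the points of
codimension $i$, of the stalks of the $i$-fold contraction ${\cal F}_{-i}$.
See \cite[4.34, 4.37, 5.7]{Vpre} and \cite[Lectures 23--24]{MVW}.

\item[(A4)] Let $t\in H^{1,1}({\bf G}_m)$ be the class of the coordinate.
For smooth $X$, the map $(u,v)\mapsto u+vt$ is an isomorphism
$$H^{p,q}(X)\oplus H^{p-1,q-1}(X)\to H^{p,q}(X\times{\bf G}_m)$$
\cite[Theorem 2.4]{Red}. In characteristic $\ne2$ the same formula holds
for the groups $H^p_{et}(-,\mu_2^{\oo q})$, by \'etale purity and homotopy
invariance.
\end{description}

\subsection{Appendix B. The \v Cech simplicial scheme}

The hypercohomology of a smooth simplicial scheme is computed by the
homotopy limit of the hypercohomology complexes of its terms. So a morphism
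which induces isomorphisms on the hypercohomology of all terms induces one
on the hypercohomology of the simplicial schemes. This requires no
boundedness of the coefficients.

For a nonempty smooth $k$-scheme $Q$, let $\X$ be the simplicial scheme
with $\X_j=Q^{j+1}$, whose faces omit a coordinate and whose degeneracies
repeat one. Let $\wt\X$ be the cone of $\X_+\to(\Spec k)_+$. For any
complex of sheaves $K$ there is an exact sequence
$$\HH^{p-1}(\X,K)\to\wt\HH^p(\wt\X,K)\to\HH^p(k,K)\to\HH^p(\X,K).$$

\begin{lemma}\label{cech}
The pointed simplicial sheaf $\wt\X\wedge Q_+$ is contractible, and the
reduced \'etale cohomology of $\wt\X$ is zero.
\end{lemma}
\begin{proof}
For a scheme $S$, the simplicial set $\X(S)$ is the nerve of the groupoid
with objects $Q(S)$ and exactly one arrow between any two objects. It is
contractible whenever $Q(S)\ne\emptyset$. Hence $\X\times Q\to Q$ is a weak
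equivalence on $S$-points for every $S$, which gives the first claim. Since
$Q$ has a point over a finite separable extension of $k$, the map
$\X\to\Spec k$ is a weak equivalence locally in the \'etale topology. This
gives the second claim.
\end{proof}

\end{document}
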